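\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Infinite time blowup for the Zakharov system]{Infinite time blowup for the two dimensional Zakharov system at the mass of the soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the two dimensional Zakharov system has solutions with the mass of the soliton that blow up in infinite time, at an exponential rate. We find the largest exponent allowed by the Hamiltonian, and prove that exactly one radial blowup solution attains it, up to phase and time translation.
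\end{abstract}
\maketitle

\section{Introduction}
The Zakharov system \cite{Zak} on $\R^2$ can be written as
\begin{equation}\label{Z}
iu_t+\Delta u=nu,\qquad n_t+\nabla\cdot v=0,\qquad v_t+\nabla(n+|u|^2)=0,
\end{equation}
where $u$ is complex valued, $n$ is real valued, and $v$ is a curl free vector field. Eliminating $v$ gives $n_{tt}-\Delta n=\Delta|u|^2$. We write $z=(u,n,v)$ and work in the energy space $\cH=H^1\times L^2\times L^2$. The $L^2$ norm is denoted by $\|\cdot\|$.

\begin{theorem}\label{lwp}
For any data in $\cH$, \eqref{Z} has a unique maximal solution $z\in C(I;\cH)$.
\begin{enumerate}
\item If an endpoint of $I$ is finite, then $\|z(t)\|_{\cH}$ is unbounded near it.
\item On compact subintervals of $I$, the solution depends continuously on the data.
\item Regularity in $H^{k+1}\times H^k\times H^k$ persists on $I$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite{BC} and \cite{GTV}, and \cite{MN} for uniqueness in $C(I;\cH)$.
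\end{proof}

Solutions conserve the mass $\|u\|^2$ and the Hamiltonian
\begin{equation}\label{H}
H=\int|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|v|^2
=\Big(\|\nabla u\|^2-\tfrac12\|u\|_{L^4}^4\Big)+\tfrac12\|n+|u|^2\|^2+\tfrac12\|v\|^2 .
\end{equation}
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^3=Q$. Then $(e^{it}Q,-Q^2,0)$ is a soliton for \eqref{Z}. By the sharp Gagliardo--Nirenberg inequality of \cite{W83},
\begin{equation}\label{GN}
\|u\|_{L^4}^4\le2\|Q\|^{-2}\|u\|^2\|\nabla u\|^2,
\end{equation}
a solution with $\|u\|<\|Q\|$ is bounded in $\cH$ for all time. When $\|u\|=\|Q\|$, the three terms on the right of \eqref{H} are nonnegative, but they do not control $\|\nabla u\|$. The closest earlier result is due to Glangetas and Merle.

\begin{theorem}\label{GM}
Every solution with $\|u\|=\|Q\|$ is global. There are solutions that blow up in finite time with $\|u\|-\|Q\|$ positive and arbitrarily small.
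\end{theorem}
\begin{proof}
See \cite{GM2} for the first statement and \cite{GM1} for the second.
\end{proof}

Theorem \ref{GM} does not say whether solutions with the mass of the soliton are bounded, and to our knowledge this question has remained open. Work on blowup for \eqref{Z} in the plane has concerned larger masses. Merle \cite{M96} proved that radial solutions with $H<0$ blow up in finite or infinite time, and Liu \cite{Liu} recently excluded the second alternative for regular data. The stability of the solutions of \cite{GM1} is proved in \cite{GLM}.

Setting $n=-|u|^2$ in the first equation of \eqref{Z} gives the mass-critical nonlinear Schr\"odinger equation, for which the threshold is understood. Merle \cite{M93} classified finite time blowup at the mass of $Q$. Dodson \cite{D1}, \cite{D2} proved that every non-scattering solution of this mass is a soliton or its pseudoconformal image. In particular, no such solution has $\|\nabla u(t)\|\to\infty$ as $t\to\infty$. Infinite time blowup at a logarithmic rate does occur with several bubbles \cite{MR} and on the torus \cite{Chen}.

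For \eqref{Z} the roles of finite and infinite time turn out to be exchanged. Put
\begin{equation}
Y(x)=xQ(x)^2,\qquad K=\|Y\|^2,\qquad \kappa_H=\sqrt{2H/K},\qquad f_\lambda(x)=\lambda^{-1}f(x/\lambda).
\end{equation}

\begin{theorem}\label{upper}
Every solution with $\|u\|=\|Q\|$ satisfies $\|\nabla u(t)\|\le Ce^{\kappa_H|t|}$ for all $t\in\R$, where $C$ depends on the solution.
\end{theorem}

For a real $h\in C_c^\infty(\R)$ with $\int h=0$, define
\begin{equation}\label{rad}
n^*(t,x)=\int_{S^1}h(t-x\cdot\omega)\,d\omega,\qquad v^*(t,x)=\int_{S^1}h(t-x\cdot\omega)\,\omega\,d\omega .
\end{equation}
This is a radial solution of $n^*_t+\nabla\cdot v^*=0$, $v^*_t+\nabla n^*=0$, which vanishes for $|x|\le t-C$. Taking the Fourier transform shows that it is bounded in every $H^k$, and that it is nonzero when $h\ne0$.

\begin{theorem}\label{exist}
Let $\kappa>0$, $\lambda=e^{-\kappa t}$, and let $h$ be as above. There exist a radial solution with $\|u\|=\|Q\|$ and a real function $\vartheta(t)$ such that, as $t\to\infty$,
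\begin{equation}\label{asym}
\|u-e^{i\vartheta}Q_\lambda\|_{H^1}+\|n+Q_\lambda^2-n^*\|+\|v-\kappa Y_\lambda-v^*\|\lesssim\lambda^{3/4}.
\end{equation}
In particular, $\|\nabla u(t)\|=\|\nabla Q\|e^{\kappa t}+o(1)$. The Hamiltonian of this solution is
\begin{equation}\label{Hval}
H=\tfrac K2\kappa^2+\tfrac12\|n^*\|^2+\tfrac12\|v^*\|^2 .
\end{equation}
\end{theorem}

Thus, for each $H>0$, every exponent in $(0,\kappa_H]$ occurs, and Theorem \ref{upper} is sharp. Let $z_\kappa$ be the solution of Theorem \ref{exist} with $h=0$.

\begin{theorem}\label{rigid}
Let $z$ be a radial solution with $\|u\|=\|Q\|$ and $\|\nabla u(t)\|\to\infty$ as $t\to\infty$. Then
\begin{equation}\label{lim}
\kappa=\lim_{t\to\infty}t^{-1}\log\|\nabla u(t)\|
\end{equation}
exists and lies in $[0,\kappa_H]$. Moreover, $\kappa=\kappa_H$ if and only if $z=z_{\kappa_H}$ up to a time translation and a constant phase in $u$.
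\end{theorem}

\begin{remark}
Theorem \ref{upper} requires no symmetry. We do not prove Theorem \ref{rigid} for nonradial solutions, and we do not decide whether the exponent $\kappa=0$ occurs.
\end{remark}

The main idea comes from \cite{D1}. At the mass of $Q$, conservation of mass turns the linear term in a localized virial identity into the squared $L^2$ norm of the remainder. The coercivity of the energy then gives the identity a sign, without any spatial decay of the solution, and in \cite{D1} this leads to monotonicity of the scale $\lambda$. Here we apply this mechanism to the virial identity of \cite{M96}. The monotone quantity is now $-\dot\lambda/\lambda$, which the Hamiltonian bounds by $\kappa_H$. Applied to the difference of two solutions, the same mechanism gives both existence and uniqueness.

Several other tools are borrowed. Theorem \ref{upper} is a quantitative form of the argument in \cite{GM2}, which rests on the $L^2$ bound for $v$. Integration backward from infinity goes back to \cite{M90}, and approximate solutions of arbitrary order are used at a threshold in \cite{DM}. Adding a virial term to the energy is an idea of \cite{RS}, used for wave maps in \cite{JL}. Differentiating \eqref{Z} in time to avoid a loss of derivatives is an idea of \cite{OT}.

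\section{Reductions}
Let $(f,g)=\Re\int f\cdot\bar g$, $\Lambda=1+x\cdot\nabla$, and $R_\theta z=(e^{-i\theta}u,n,v)$. A radial vector field is identified with its radial component. Constants may depend on $H$, $\kappa$ and $h$. For $\lambda>0$ set
\begin{equation}
\|f\|_\lambda^2=\|\nabla f\|^2+\lambda^{-2}\|f\|^2,\qquad \|(f,\nu,w)\|_\lambda^2=\|f\|_\lambda^2+\|\nu\|^2+\|w\|^2 .
\end{equation}
Given $\kappa>0$, the model for blowup is
\begin{equation}
S(t)=(Q_\lambda,-Q_\lambda^2,\kappa Y_\lambda),\qquad\lambda=e^{-\kappa t}.
\end{equation}
Theorem \ref{rigid} splits into two statements.

\begin{theorem}\label{mono}
Under the hypotheses of Theorem \ref{rigid}, the limit \eqref{lim} exists. If $\kappa=\kappa_H$, then after a time translation, for large $t$,
\begin{equation}\label{close}
\inf_\theta\|R_\theta z(t)-S(t)\|_\lambda\lesssim\lambda^{3/4},\qquad\lambda=e^{-\kappa t}.
\end{equation}
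\end{theorem}

\begin{theorem}\label{uniq}
Let $\kappa>0$. A radial solution with $\|u\|=\|Q\|$ that satisfies \eqref{close} for large $t$ equals $R_{\theta_0}z_\kappa$ for some constant $\theta_0$.
\end{theorem}

\begin{proof}[Proof that Theorems \ref{upper}, \ref{exist}, \ref{mono} and \ref{uniq} imply Theorem \ref{rigid}]
The limit exists by Theorem \ref{mono}. By Theorem \ref{upper} it lies in $[0,\kappa_H]$, and $\kappa_H>0$ because the solution is unbounded. If $\kappa=\kappa_H$, then Theorems \ref{mono} and \ref{uniq} identify the solution. The converse follows from \eqref{asym} and \eqref{Hval}.
\end{proof}

\section{Decomposition of a concentrated solution}
Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. We use the following facts from \cite{W85} and \cite{Kw}.
\begin{itemize}
\item $L_-\ge0$ has kernel spanned by $Q$, the kernel of $L_+$ is spanned by the components of $\nabla Q$, and $L_+\Lambda Q=-2Q$.
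\item On $Q^\perp$, the form of $L_-$ is coercive in $H^1$. The form of $L_+$ is nonnegative there, and is coercive in $H^1$ modulo the span of $\Lambda Q$ and $\nabla Q$.
\end{itemize}
By elliptic regularity, $L_+$ is invertible on radial Schwartz functions, and $L_-$ is invertible on those orthogonal to $Q$.

Let $\Theta(y)=\int_{|y|}^\infty rQ(r)^2\,dr$, so that $\nabla\Theta=-Y$. Since $2Q\Lambda Q=\nabla\cdot Y$,
\begin{equation}\label{nondeg}
(2Q\Lambda Q,\Theta)=K,\qquad(\partial_j(Q^2),\partial_k\Theta)=\tfrac12\|Q\|_{L^4}^4\delta_{jk}.
\end{equation}
For $\epsilon=\epsilon_1+i\epsilon_2\in H^1$ and real $\eta\in L^2$, put $d^2=\|\epsilon\|_{H^1}^2+\|\eta\|^2$ and
\begin{align*}
\cQ(\epsilon,\eta)&=\int|\nabla\epsilon|^2+|\epsilon|^2-Q^2|\epsilon|^2+2Q\epsilon_1\eta+\tfrac12\eta^2,\\
\mathcal O&=(\epsilon,Q)^2+(\epsilon,iQ)^2+(\eta,\Theta)^2+|(\eta,\nabla\Theta)|^2 .
\end{align*}

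\begin{lemma}\label{coer}
There are $c,C>0$ such that $\cQ\ge cd^2-C\mathcal O$ and, for all $R\ge1$,
\begin{equation}\label{loccoer}
\cQ-\int_{|y|>R}\big(|\nabla\epsilon|^2+\tfrac12\eta^2\big)\ge c\|\epsilon\|^2-C\mathcal O-CR^{-2}d^2 .
\end{equation}
\end{lemma}
\begin{proof}
Since $\cQ$ is a bounded form, it suffices to prove the first bound when $\mathcal O=0$. Completing the square,
\[
\cQ=(L_+\epsilon_1,\epsilon_1)+(L_-\epsilon_2,\epsilon_2)+\tfrac12\|\eta+2Q\epsilon_1\|^2 .
\]
Hence there is $\phi$ in the span of $\Lambda Q$ and $\nabla Q$ with $\|\epsilon-\phi\|_{H^1}^2+\|\eta+2Q\phi\|^2\lesssim\cQ$. Pairing $\eta+2Q\phi$ with $\Theta$ and $\nabla\Theta$ and using \eqref{nondeg} gives $\|\phi\|_{H^1}^2\lesssim\cQ$.

Next let $0\le\chi\le1$ be a cutoff at scale $R$, equal to $1$ for $|y|\le R/2$ and to $0$ for $|y|\ge R$. We have $\|\nabla(\chi\epsilon)\|^2=\int\chi^2|\nabla\epsilon|^2-\chi\Delta\chi|\epsilon|^2$, and $Q$, $\Theta$ decay exponentially. So the left side of \eqref{loccoer} is at least $\cQ(\chi\epsilon,\chi\eta)+\int(1-\chi^2)|\epsilon|^2-CR^{-2}d^2$. Apply the first bound to $(\chi\epsilon,\chi\eta)$.
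\end{proof}

The scale will be chosen from $n$ rather than from $u$, since $n$ varies more slowly.

\begin{theorem}\label{dec}
Let $z$ be a solution with $\|u\|=\|Q\|$. There is $C_0=C_0(H)$ such that, whenever $\|\nabla u(t)\|\ge C_0$, there are unique $\lambda>0$, $x_0\in\R^2$, $\theta\in\R/2\pi\mathbb Z$ and $\beta\in\R$ for which, with $y=(x-x_0)/\lambda$,
\begin{equation}\label{decomp}
u=e^{i\theta}\lambda^{-1}(Q+\epsilon)(y),\qquad n=\lambda^{-2}(-Q^2+\eta)(y),\qquad v=\lambda^{-1}(\beta Y+w)(y),
\end{equation}
$d$ is small, and $(\epsilon,iQ)$, $(\eta,\Theta)$, $(\eta,\nabla\Theta)$, $(w,Y)$ vanish. The function $\beta$ is continuous, $\lambda$ is $C^1$, and
\begin{gather}
\cE:=H-\tfrac K2\beta^2\sim\|w\|^2+\lambda^{-2}d^2,\qquad\|\nabla u\|=\lambda^{-1}\|\nabla Q\|+O(1),\label{E}\\
-\dot\lambda/\lambda=\beta\,(1+O(d)).\label{lam}
\end{gather}
If $z$ is radial then $x_0=0$.
\end{theorem}
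\begin{proof}
Rescale so that $\|\nabla u\|=\|\nabla Q\|$. By \eqref{H} and \eqref{GN}, the rescaled quantities $\|\nabla u\|^2-\frac12\|u\|_{L^4}^4$ and $\|n+|u|^2\|^2$ are $O(C_0^{-2})$. By the variational characterization of $Q$ (see \cite{W86}), $(u,n)$ is then close to $(Q,-Q^2)$ in $H^1\times L^2$, up to a phase and a translation. The implicit function theorem and \eqref{nondeg} give $(\lambda,x_0,\theta)$. These are $C^1$ in time because $u,n\in C^1(H^{-1})$. The condition on $w$ defines $\beta$. For radial $z$, uniqueness forces $x_0=0$.

Using $L_-Q=0$ and $\|Q+\epsilon\|^2=\|Q\|^2=\frac12\|Q\|_{L^4}^4$, we obtain the exact identity
\begin{equation}\label{exact}
\int|\nabla u|^2+n|u|^2+\tfrac12n^2=\lambda^{-2}\Big(\cQ(\epsilon,\eta)+\int\eta|\epsilon|^2\Big).
\end{equation}
It does not use the orthogonality conditions. Also $2(\epsilon,Q)=-\|\epsilon\|^2$, so $\mathcal O\lesssim d^4$. Since $\|v\|^2=K\beta^2+\|w\|^2$, Lemma \ref{coer} gives the first part of \eqref{E}. In particular $d\lesssim\lambda$, which gives the second part.

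Finally, $\int n\,\Theta((x-x_0)/\lambda)\,dx$ is constant in time. Differentiate it using $n_t=-\nabla\cdot v$. The term with $\dot x_0$ vanishes because $(\eta,\nabla\Theta)=0$, and we get
\[
-K\beta-\frac{\dot\lambda}\lambda\big(K-(\eta,y\cdot Y)\big)=0 .
\]
This proves \eqref{lam}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
By \eqref{E}, $|\beta|\le\kappa_H$ and $d\lesssim\lambda$. So by \eqref{lam}, on any interval where $\|\nabla u\|\ge C_0$,
\[
\Big|\frac d{dt}(\lambda^{-1}+C)\Big|\le\kappa_H(\lambda^{-1}+C).
\]
Integrate this from time $0$, or from the last time at which $\|\nabla u\|=C_0$, and use \eqref{E}. By \eqref{H}, $\|z\|_{\cH}\lesssim1+\|\nabla u\|$, so the solution is global.
\end{proof}

\section{A localized Morawetz estimate}
From now on all solutions are radial, and $r=|x|$. Define the $C^2$ function
\begin{equation}
g_1(r)=r\quad(r\le1),\qquad g_1(r)=\frac83-\frac2r+\frac1{3r^3}\quad(r\ge1).
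\end{equation}
For $0<\rho\le1$ let $g(r)=\rho g_1(r/\rho)$, $X=g(r)x/r$ and $\psi=g/r-g'$. Then $\dv X=2g'+\psi$ belongs to $W^{2,\infty}$. For $r\le\rho$ we have $X=x$ and $\psi=0$. Moreover,
\begin{equation}\label{gprop}
|X|\le\min(r,3\rho),\qquad0<g'\le1,\qquad0\le\psi\le\tfrac12,\qquad r\psi+r^2|\psi'|\lesssim\rho .
\end{equation}
Indeed, when $\rho=1$ and $r\geq1$, $\psi=\frac8{3r}-\frac4{r^2}+\frac4{3r^4}$. Its maximum is at $r=1+\sqrt3$, and is less than $0.47$.

The virial identity of \cite{M96}, localized by $X$, reads
\begin{multline}\label{vir}
\frac d{dt}\int X\cdot\big(\Im(\bar u\nabla u)+nv\big)\\
=\int2g'|u_r|^2+\dv X\big(n|u|^2+\tfrac12n^2\big)-\tfrac12(\Delta\dv X)|u|^2-\tfrac12\psi v^2 .
\end{multline}
It follows by integrating $X$ against the local conservation of momentum,
\[
\partial_t\big(\Im(\bar u\partial_ku)+nv_k\big)=-\partial_l\big(2\Re(\partial_k\bar u\,\partial_lu)+v_kv_l\big)+\partial_k\big(\tfrac12\Delta|u|^2-n|u|^2-\tfrac12n^2+\tfrac12|v|^2\big).
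\]
The last term of \eqref{vir} has the wrong sign. To remove it we use the weight $g_1$, which is a Morawetz weight for the radial wave equation in four dimensions.

\begin{lemma}\label{free}
For real radial $\nu\in L^2$ let $\Phi_\nu=r^{-1}\int_0^r\nu(s)s\,ds$. Then $\|\Phi_\nu/r\|\lesssim\|\nu\|$ and
\[
\int_{\R^2}g'\nu^2-\tfrac12\psi'\Phi_\nu\nu\ge0 .
\]
\end{lemma}
\begin{proof}
The first bound is Hardy's inequality. For the second, we may take $\rho=1$ and $\nu\in C_c^\infty$. Put $\phi=\Phi_\nu/r$, so that $\nu=r\phi'+2\phi$. After integrating the term $\phi\phi'$ by parts, the integral equals $2\pi$ times
\[
\int_0^\infty g'r^3(\phi')^2+\big(-2r^2g''-\tfrac14r^2\psi'+\tfrac14r^3\psi''\big)\phi^2\,dr .
\]
The coefficient of $\phi^2$ is $0$ for $r<1$ and $2$ for $r>1$.
\end{proof}

Define
\begin{equation}
\Phi=\Phi_n+\frac{\|Q\|^2}{2\pi r},\qquad\cW=\int X\cdot\big(\Im(\bar u\nabla u)+nv\big)-\frac12\int\psi v\Phi .
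\end{equation}

\begin{theorem}\label{mor}
Let $\|u\|=\|Q\|$. On any interval where Theorem \ref{dec} applies and $\lambda\le\rho^2$,
\begin{gather}
|\cW+K\beta|\le C\rho\,\cE+C_\rho\lambda^2,\label{Wsize}\\
\dot\cW\ge c\lambda^{-2}\|\epsilon\|^2-C_\rho\big(\lambda^{1/2}\cE+\lambda^{10}\big),\label{Wdot}
\end{gather}
where $c$ and $C$ do not depend on $\rho$.
\end{theorem}
\begin{proof}
Let $\tilde n=n+Q_\lambda^2$, so that $\|\tilde n\|^2\lesssim\cE\le H$ and
\begin{equation}\label{Phi}
\Phi=\Phi_{\tilde n}+r^{-1}\int_r^\infty Q_\lambda^2\,s\,ds .
\end{equation}
On $\{r\ge\rho\}$, every contribution of $Q_\lambda$ or $Y_\lambda$ is $O_\rho(\lambda^{10})$. In particular $\|u\|_{L^4(r\ge\rho)}^2\lesssim_\rho\lambda\cE+\lambda^{10}$, and $\|u\|_{L^2(r\geq\rho)}^2\lesssim_\rho\lambda^2\cE+\lambda^{10}$.

Insert \eqref{decomp} into $\cW$. Since $xQ_\lambda^2=Y_\lambda$,
\[
-\int X\cdot v\,Q_\lambda^2=-K\beta+O_\rho(\lambda^{10}).
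\]
By $|X|\le r$, the other terms containing $Q$ are $O(d)=O(\lambda\cE^{1/2})$. By \eqref{gprop}, \eqref{Phi} and Hardy's inequality, the remaining terms are $O(\rho\cE)+O_\rho(\lambda^{10})$. This proves \eqref{Wsize}.

Next, $\Phi_t=-v$ and $(r\Phi)'=rn$, so
\[
\frac d{dt}\int\psi v\Phi=-\int\psi v^2+\int(n+|u|^2)(\psi n+\psi'\Phi).
\]
Combining this with \eqref{vir},
\begin{equation}\label{Wid}
\dot\cW=2\int g'\big(|u_r|^2+n|u|^2+\tfrac12n^2\big)-\frac12\int\psi'\Phi n+\frac12\int\big(\psi n-\psi'\Phi-\Delta\dv X\big)|u|^2 .
\end{equation}
All terms here are continuous on $\cH$, so the identity extends from smooth solutions by Theorem \ref{lwp}. The last integral is supported in $\{r\ge\rho\}$ and is $O_\rho(\lambda\cE+\lambda^{10})$.

In the first term of \eqref{Wid}, replace $g'$ by $1$ wherever a factor of $Q$ or $\nabla Q$ is present. This is the step taken from \cite{D1}: conservation of mass, in the form \eqref{exact}, supplies the full norm $\|\epsilon\|^2$ even though the weight is localized. The first term becomes
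\[
2\lambda^{-2}\Big(\cQ-\int\big(1-g'(\lambda|y|)\big)\big(|\nabla\epsilon|^2+\tfrac12\eta^2\big)dy+O(d^3)\Big)+O_\rho(\lambda^{10}).
\]
Apply \eqref{loccoer} with $R=\lambda^{-1/2}$, noting that $g'=1$ for $r\le\lambda^{1/2}$. With $\nu=\tilde n\,\mathbf 1_{r>\lambda^{1/2}}$, the first term is at least
\[
c\lambda^{-2}\|\epsilon\|^2+\int g'\nu^2-C\lambda\cE-C_\rho\lambda^{10}.
\]
Finally, by \eqref{Phi} and the Cauchy--Schwarz inequality, $r|\Phi-\Phi_\nu|\lesssim_\rho\lambda^{1/2}\cE^{1/2}+\lambda^{10}$ for $r\ge\rho$. Hence
\[
\int\psi'\Phi n=\int\psi'\Phi_\nu\nu+O_\rho(\lambda^{1/2}\cE+\lambda^{10}),
\]
and Lemma \ref{free} gives \eqref{Wdot}.
\end{proof}

\section{Monotonicity of $\beta$}
\begin{proof}[Proof of Theorem \ref{mono}]
Theorem \ref{dec} applies for large $t$, and $\lambda(t)\to0$. Let $\bar\kappa=\limsup_{t\to\infty}\beta(t)$. If $\bar\kappa\le0$, then \eqref{lam} and $\lambda\to0$ show that the limit \eqref{lim} exists and is zero.

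Suppose that $\bar\kappa>0$. Take $\rho$ so small that $2C\rho H\le K\bar\kappa/8$, where $C$ is the constant in \eqref{Wsize}. If $t$ is large and $\beta\ge\bar\kappa/2$ on $[t,t']$, then \eqref{lam} gives $\lambda(s)\le\lambda(t)e^{-\bar\kappa(s-t)/4}$ on this interval. Integrating \eqref{Wdot} and using \eqref{Wsize},
\begin{equation}\label{bmono}
K\beta(t)\ge K\beta(t')-2C\rho H-C'\lambda(t)^{1/2},
\end{equation}
where $C'$ depends on $\rho$ and $\bar\kappa$ but not on $t$ or $t'$. Choose $T$ so large that the last term is at most $K\bar\kappa/8$ for $t\ge T$. If $\beta(t')\ge7\bar\kappa/8$, a continuity argument backward in time shows that $\beta\geq5\bar\kappa/8$ on $[T,t']$, and so \eqref{bmono} holds there.

Let $t'\to\infty$ along a sequence on which $\beta\to\bar\kappa$, then let $t\to\infty$, and then $\rho\to0$. This gives $\beta(t)\to\bar\kappa$. By \eqref{E} and \eqref{lam}, the limit \eqref{lim} exists and $\kappa=\bar\kappa$.

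Now suppose that $\kappa=\kappa_H$, which is positive by Theorem \ref{upper}. Then $\cE=\frac K2(\kappa-\beta)(\kappa+\beta)\to0$. Fix $\rho$ small. By \eqref{Wsize}, $\cW+K\kappa\to0$ and $\cE\lesssim(\cW+K\kappa)+C\lambda^2$. Integrating \eqref{Wdot} from $t$ to $\infty$,
\[
\cE(t)\lesssim\lambda(t)^2+\lambda(t)^{1/2}\sup_{s\ge t}\cE(s).
\]
Since $\lambda$ is eventually decreasing, this gives $\cE\lesssim\lambda^2$. Therefore $d\lesssim\lambda^2$, $\|w\|\lesssim\lambda$ and $|\beta-\kappa|\lesssim\lambda^2$. By \eqref{lam}, after a time translation, $\lambda=e^{-\kappa t}(1+O(\lambda^2))$. The left side of \eqref{close} is then $O(\lambda)$.
\end{proof}

\section{An approximate solution}
In this section $\kappa>0$ is fixed and $\lambda=e^{-\kappa t}$. We write $\lesssim\lambda^{a-}$ for a bound $\lesssim_b\lambda^b$ that holds for every $b<a$.

Let $\cS_a$ be the class of smooth maps from some half line $[T,\infty)$ to radial Schwartz functions of $y$, all of whose $t$-derivatives are $\lesssim\lambda^{a-}$ in every Schwartz seminorm. The same notation is used for scalars and for radial vector fields. A smooth radial function $G(t,y)$ is a \emph{multiplier of order $a$} if each of its derivatives is $\lesssim\lambda^{a-}$ times a power of $1+|y|$. Such a function maps $\cS_b$ to $\cS_{a+b}$.

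We first solve the acoustic equations exactly. Let $a\ge0$, and let $\varrho\in\cS_a$ be real with $\int\varrho\,dy$ independent of $t$. By radial integration there are unique $V_0,\Pi_0\varrho\in\cS_a$ with
\begin{equation}\label{Pi0}
\nabla\cdot V_0=\varrho_t+\kappa\nabla\cdot(y\varrho),\qquad\nabla\Pi_0\varrho=-(\partial_t+\kappa\Lambda)V_0 .
\end{equation}
The field $V_0$ is rapidly decreasing because the right side of its equation has mean zero. Put $m_0=(\Pi_0\varrho)(t,x/\lambda)$, and let $(m_1,v_1)$ solve
\begin{equation}\label{m1}
\partial_tm_1+\nabla\cdot v_1=-\partial_tm_0,\qquad\partial_tv_1+\nabla m_1=0,
\end{equation}
with zero data at $t=\infty$. Then
\begin{equation}\label{NV}
N=m_0+m_1-\lambda^{-2}\varrho(t,x/\lambda),\qquad V=(V_0)_\lambda+v_1
\end{equation}
satisfy $N_t+\nabla\cdot V=0$ and $V_t+\nabla(N+\lambda^{-2}\varrho(t,x/\lambda))=0$. Set $(\Pi_1\varrho)(t,y)=m_1(t,\lambda y)$ and $\Pi=\Pi_0+\Pi_1$. These operators are linear.

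\begin{lemma}\label{wave}
$\Pi_1\varrho$ is a multiplier of order $a+2$, and $\|\partial_t^j(\lambda\nabla)^k(m_1,v_1)\|\lesssim\lambda^{a+1-}$ for all $j,k$.
\end{lemma}
\begin{proof}
Let $0\le\sigma<1$. Since $L^{2/(1+\sigma)}\subset H^{-\sigma}$,
\[
\|\partial_t^j\nabla^km_0\|_{H^{-\sigma}}\lesssim\lambda^{a+1+\sigma-k-}.
\]
The free acoustic flow is unitary on $H^{-\sigma}$, so Duhamel's formula gives $\|\partial_t^j(m_1,v_1)\|_{H^{-\sigma}}\lesssim\lambda^{a+1+\sigma-}$. From $\Delta m_1=\partial_t^2(m_0+m_1)$ and induction on $k$,
\[
\|\partial_t^j\nabla^km_1\|_{H^{2-\sigma}}\lesssim\lambda^{a+1+\sigma-k-}.
\]
Since $H^{2-\sigma}\subset L^\infty$, letting $\sigma\to1$ proves the first claim. For the second, take $\sigma=0$, and use \eqref{m1} and the fact that $v_1$ is curl free.
\end{proof}

\begin{theorem}\label{app}
For every $A$ there exist $T$, a real function $\Omega(t)$, and a smooth radial curve $Z=(U,N,V)$ on $[T,\infty)$, with $\|U\|=\|Q\|$, such that
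\begin{equation}\label{ref1}
iU_t+\Delta U-(N+\Omega)U=e,\qquad N_t+\nabla\cdot V=0,\qquad V_t+\nabla(N+|U|^2)=0,
\end{equation}
and
\begin{equation}\label{ref2}
\begin{gathered}
\|Z-S\|_\lambda+\lambda\|\nabla(Z-S)\|_\lambda+\|\partial_t(Z-S)\|_\lambda\lesssim\lambda^{3/4},\\
|\Omega-\lambda^{-2}|+|\partial_t(\Omega-\lambda^{-2})|\lesssim\lambda^{-1/4}.
\end{gathered}
\end{equation}
Moreover, $U=P_\lambda$ with $P-Q\in\cS_2$, and for all $j,k$,
\begin{equation}\label{poly}
\|\partial_t^j\nabla^ke\|\lesssim\lambda^{A+1-k},\qquad\|\partial_t^j\nabla^kZ\|\lesssim\lambda^{-1-k},\qquad|\partial_t^j\Omega|\lesssim\lambda^{-2}.
\end{equation}
\end{theorem}
\begin{proof}
Suppose that
\begin{equation}\label{Pcond}
P-Q\in\cS_2,\qquad\omega-1\in\cS_2,\qquad\|P(t)\|=\|Q\|,
\end{equation}
where $\omega=\omega(t)$ is real. Put $U=P_\lambda$ and $\Omega=\lambda^{-2}\omega$, and define $N,V$ by \eqref{NV} with $\varrho=|P|^2$. Then \eqref{ref1} holds with $e=\lambda^{-2}\Psi_\lambda$, where
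\begin{equation}
\Psi=\Delta P-\omega P+|P|^2P+i\lambda^2(\partial_t+\kappa\Lambda)P-\lambda^2\Pi(|P|^2)P .
\end{equation}
Lemma \ref{wave} gives \eqref{ref2} and the bounds on $Z$ in \eqref{poly}. So it suffices to arrange that $\Psi\in\cS_{A+4}$. The choice $P=Q$, $\omega=1$ gives $\Psi\in\cS_2$. Assuming that $\Psi\in\cS_a$ with $a\ge2$ even, we improve this to $\cS_{a+2}$ in two steps.

\medskip\noindent\textbf{Step 1: we may assume that $(\Re\Psi,\Lambda Q)\in\cS_{a+2}$.}
For a real function $\alpha(t)$ write $f^\alpha(y)=e^\alpha f(e^\alpha y)$. When $\varrho=(Q^\alpha)^2$, \eqref{Pi0} gives $V_0=(\kappa+\dot\alpha)Y^\alpha$. Therefore $G_\alpha(y)=(\Pi_0\varrho)(e^{-\alpha}y)$ satisfies
\[
\nabla G_\alpha=-\ddot\alpha Y-(\kappa+\dot\alpha)^2\Lambda Y .
\]
Since $2Q\Lambda Q=\nabla\cdot Y$ and $(\Lambda Y,Y)=0$,
\begin{equation}\label{geo}
(G_\alpha Q,\Lambda Q)=\tfrac K2\ddot\alpha .
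\end{equation}
When $a=2$ we have $P=Q$ and $\Re\Psi+\lambda^2G_0Q\in\cS_4$, so \eqref{geo} proves the claim.

When $a\ge4$, take $\alpha\in\cS_{a-2}$ and replace $(P,\omega)$ by $(P^\alpha,e^{2\alpha}\omega)$. This preserves \eqref{Pcond}. The new error $\Psi'$ satisfies
\begin{multline*}
(\Psi')^{-\alpha}=e^{2\alpha}\Psi+i\lambda^2\big[(1-e^{2\alpha})(\partial_t+\kappa\Lambda)+\dot\alpha\Lambda\big]P\\
+\lambda^2\big[e^{2\alpha}\Pi(|P|^2)-\Pi(|P^\alpha|^2)(e^{-\alpha}\cdot)\big]P .
\end{multline*}
The last bracket is a multiplier of order $a-2$, so $\Psi'\in\cS_a$. Now $|P^\alpha|^2-|P|^2$ and $(Q^\alpha)^2-Q^2$ have mean zero, belong to $\cS_{a-2}$, and differ by an element of $\cS_a$. Also, $\Pi(|P|^2)-G_0$ has order $2$. By Lemma \ref{wave}, the last bracket therefore equals $e^{2\alpha}G_0-G_\alpha$ up to order $a$. Modulo $\cS_{a+2}$ we may replace $P$ by $Q$ in the remaining factors, and then the second term is purely imaginary. By \eqref{geo},
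\[
(\Re\Psi',\Lambda Q)=(\Re\Psi,\Lambda Q)-\tfrac K2\lambda^2\ddot\alpha\quad\text{modulo }\cS_{a+2}.
\]
Solving $\ddot\alpha=2K^{-1}\lambda^{-2}(\Re\Psi,\Lambda Q)$ by integrating twice from infinity gives the required $\alpha\in\cS_{a-2}$.

\medskip\noindent\textbf{Step 2: correction of the profile.}
Since $(\Psi,iP)=\frac12\lambda^2\frac d{dt}\|P\|^2=0$, we have $(\Im\Psi,Q)\in\cS_{a+2}$. So there is $\xi=\xi_1+i\xi_2\in\cS_a$ with
\[
L_+\xi_1=\Re\Psi,\qquad L_-\xi_2-\Im\Psi\in\cS_{a+2}.
\]
By Step 1, $(\xi_1,Q)=-\frac12(\Re\Psi,\Lambda Q)\in\cS_{a+2}$, and hence $\|P+\xi\|^2-\|Q\|^2\in\cS_{a+2}$. Replace $P$ by $\|Q\|(P+\xi)/\|P+\xi\|$, which equals $P+\xi$ modulo $\cS_{a+2}$. Then \eqref{Pcond} still holds. Modulo $\cS_{a+2}$, the new error is $\Psi-L_+\xi_1-iL_-\xi_2$, and so it belongs to $\cS_{a+2}$.
\end{proof}

\section{A Morawetz estimate for the difference of two solutions}
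\begin{definition}
A \emph{reference curve} is a locally Lipschitz radial curve $Z=(U,N,V):[T,\infty)\to\cH$ with $\|U\|=\|Q\|$ that satisfies \eqref{ref1} and \eqref{ref2} at almost every time, for some real $\Omega\in C^1$ and some $e\in C(H^1)$.
\end{definition}

Let $z$ be a radial solution with $\|u\|=\|Q\|$, and let $(n^*,v^*)$ be given by \eqref{rad}. We compare $z$ at time $t$ with a reference curve at a different time $\tau$:
\begin{equation}\label{zeta}
\zeta=(f,\nu,w)=R_\theta z(t)-(0,n^*,v^*)(t)-Z(\tau),\qquad D=\|\zeta\|_\lambda,\qquad\lambda=e^{-\kappa\tau}.
\end{equation}
In this section $Z$, $S$, $\Omega$ and $e$ are evaluated at $\tau$, and $\tau$ is large. We require
\begin{equation}\label{orth}
\int\nu\,\Theta(x/\lambda)\,dx=0,\qquad(f,iQ_\lambda)=0 .
\end{equation}

\begin{lemma}\label{ift}
Suppose that $D=D_0\le1$ at $(\tau_0,\theta_0)$. Then there is a locally unique pair $(\tau,\theta)$ satisfying \eqref{orth}. It is $C^1$ in $t$, and
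\[
|\tau-\tau_0|+|\theta-\theta_0|\lesssim\lambda D_0,\qquad D\lesssim D_0 .
\]
\end{lemma}
\begin{proof}
At $(\tau_0,\theta_0)$ the two expressions in \eqref{orth} are $O(\lambda D_0)$. Near this point their Jacobian in $(\tau,\theta)$ is bounded and triangular. By \eqref{nondeg} and \eqref{ref2}, its diagonal entries are close to $\kappa K$ and $-\|Q\|^2$. Apply the implicit function theorem, and use $\|Z\|_\lambda+\|Z_\tau\|_\lambda\lesssim\lambda^{-1}$.
\end{proof}

Put $p=\dot\tau-1$, $q=\dot\theta-\Omega$ and $\delta=\|e\|_\lambda+\|n^*U\|_\lambda$. With $X$ as in Section 4, define $F=F_0+\kappa F_1$, where
\begin{align*}
F_0&=\int|\nabla f|^2+(\Omega+N)|f|^2+2\nu\Re(\bar Uf)+\nu|f|^2+\tfrac12\nu^2+\tfrac12|w|^2,\\
F_1&=\int X\cdot\big(\Im(\bar f\nabla f)+\nu w\big).
\end{align*}

\begin{theorem}\label{diff}
Fix $\rho$ small, depending on $\kappa$. On any interval where \eqref{orth} holds, $\tau$ is sufficiently large, $D\le\lambda^{1/2}$ and $\delta\le1$, we have $F\sim D^2$ and
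\begin{equation}\label{Fdot}
|p|\lesssim D,\qquad|q|\lesssim\lambda^{-1}D+\delta,\qquad\dot F\ge-\kappa F-C\delta F^{1/2}.
\end{equation}
\end{theorem}
\begin{proof}
We will repeatedly use $\|f\|\le\lambda D$ and the following consequence of \eqref{GN}:
\begin{equation}\label{tri}
\int|\nu f_1f_2|\lesssim\lambda\|\nu\|\|f_1\|_\lambda\|f_2\|_\lambda .
\end{equation}
Since $\|U+f\|=\|U\|$ and $\|U-Q_\lambda\|\lesssim\lambda^{7/4}$,
\begin{equation}\label{mass}
|(f,Q_\lambda)|\lesssim\lambda^{5/2}D .
\end{equation}

Let $\epsilon(y)=\lambda f(\lambda y)$ and $\eta(y)=\lambda^2\nu(\lambda y)$. By \eqref{ref2} and \eqref{tri},
\[
F_0=\lambda^{-2}\cQ(\epsilon,\eta)+\tfrac12\|w\|^2+O(\lambda D^2).
\]
By \eqref{orth} and \eqref{mass}, $\mathcal O\lesssim\lambda^5D^2$, and by \eqref{gprop}, $|F_1|\lesssim\rho D^2$. So for $\rho$ small, Lemma \ref{coer} gives
\begin{equation}\label{Fcoer}
F\sim D^2,\qquad F\ge\tfrac13\|w\|^2 .
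\end{equation}

Next set
\[
\cG=(-\Delta+\Omega+N)f+\nu(U+f),\qquad\mu=\nu+2\Re(\bar Uf)+|f|^2,\qquad\tilde e=e-n^*(U+f).
\]
Then $|(\cG,\phi)|\lesssim D\|\phi\|_\lambda$ for all $\phi\in H^1$, and $\|\mu\|\lesssim D$. The equations for $\zeta$ are
\begin{equation}\label{zeq}
if_t=\cG+q(U+f)-ipU_\tau-\tilde e,\qquad\nu_t=-\nabla\cdot w-pN_\tau,\qquad w_t=-\nabla\mu-pV_\tau .
\end{equation}
Differentiating \eqref{orth} gives
\[
p\,(\kappa K+o(1))=O(D),\qquad q\,(\|Q\|^2+o(1))=O(\lambda^{-1}D+|p|+\delta),
\]
which proves the bounds on $p$ and $q$.

\medskip\noindent\textbf{The derivative of $F$.}
The variational derivatives of $F_0$ in $f,\nu,w$ are $2\cG,\mu,w$. Also
\[
\cG=(-\Delta+\Omega+N+\nu)(U+f)-(iU_\tau-e),
\]
and $iU_\tau-e=(-\Delta+\Omega+N)U$. Therefore $(\cG,i(U+f))=-(U_\tau,f)+(e,if)$, and
\begin{multline*}
\dot F_0=(1+p)\Big[\int(\Omega_\tau+N_\tau)|f|^2+2(\nu f,U_\tau)\Big]+2q(f,U_\tau)-2q(e,if)\\
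-p\big[2(\cG,U_\tau)+(\mu,N_\tau)+(w,V_\tau)\big]+2(\cG,i\tilde e).
\end{multline*}
Let $\mathcal A=X\cdot\nabla+\frac12\dv X$, which is skew-adjoint. Then $\dot F_1=2(\mathcal Af,if_t)+\int X\cdot(w\nu_t+\nu w_t)$. Inserting \eqref{zeq} and integrating by parts as in \eqref{vir},
\begin{multline*}
\dot F_1=\mathcal B-\int\nabla\cdot(XN)|f|^2-2((\nu+q)f,\mathcal AU)\\
-p\big[2(\mathcal Af,iU_\tau)+(w,XN_\tau)+(\nu,X\cdot V_\tau)\big]-2(\mathcal Af,\tilde e),
\end{multline*}
where
\[
\mathcal B=\int2g'|f_r|^2+\dv X\big(N|f|^2+2\nu\Re(\bar Uf)+\nu|f|^2+\tfrac12\nu^2\big)-\tfrac12(\Delta\dv X)|f|^2-\tfrac12\psi w^2 .
\]
These computations are valid for smooth $z$. The resulting expressions are continuous in $z\in\cH$. Keeping $\tau(t)$ and $\theta(t)$ fixed and using Theorem \ref{lwp}, the identities extend in integrated form to all solutions.

Thus $\dot F=I+II+III+IV$, with
\begin{align*}
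I&=\Omega_\tau\|f\|^2+\kappa\mathcal B,\\
II&=\int\big(N_\tau-\kappa\nabla\cdot(XN)\big)|f|^2+2\big((\nu+q)f,\,U_\tau-\kappa\mathcal AU\big),\\
III&=-p\big[2(\cG,U_\tau)+(\mu,N_\tau)\big]-p\big[(w,V_\tau+\kappa XN_\tau)+\kappa(\nu,X\cdot V_\tau)+2\kappa(\mathcal Af,iU_\tau)\big]\\
&\qquad+p\Big[\int(\Omega_\tau+N_\tau)|f|^2+2(\nu f,U_\tau)\Big],\\
IV&=2(\cG,i\tilde e)-2\kappa(\mathcal Af,\tilde e)-2q(e,if).
\end{align*}

\medskip\noindent\textbf{Term $I$.}
By \eqref{ref2} and \eqref{tri}, we may replace $(U,N,\Omega_\tau)$ by $(Q_\lambda,-Q_\lambda^2,2\kappa\lambda^{-2})$ at a cost $O(\lambda D^2)$. The terms $\nu|f|^2$ and $(\Delta\dv X)|f|^2$ also contribute $O(\lambda D^2)$. The weights $g'$ and $\dv X$ are nonnegative, and equal $1$ and $2$ for $r\le\rho$. So \eqref{loccoer} with $R=\lambda^{-1/2}$, together with $\psi\le\frac12$, gives
\[
I\ge-\tfrac\kappa4\|w\|^2-C\lambda D^2 .
\]

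\medskip\noindent\textbf{Term $II$.}
The components of $S$ satisfy
\begin{equation}\label{self}
\partial_\tau Q_\lambda=\kappa\Lambda Q_\lambda,\qquad\partial_\tau Q_\lambda^2=\kappa\nabla\cdot(xQ_\lambda^2),\qquad Y_\lambda=xQ_\lambda^2 .
\end{equation}
Since $X=x$ for $r\le\rho$, \eqref{ref2} gives
\[
\|N_\tau-\kappa\nabla\cdot(XN)\|+\|U_\tau-\kappa\mathcal AU\|_\lambda\lesssim\lambda^{-1/4}.
\]
By \eqref{tri} and the bound on $q$, $|II|\lesssim\lambda^{3/4}D^2+\delta D$.

\medskip\noindent\textbf{Term $III$.}
In the first bracket, replace $Z$, $Z_\tau$, $\Omega$ by $S$, $S_\tau$, $\lambda^{-2}$, and drop the terms quadratic in $\zeta$. The cost is $O(\lambda^{3/4}D+D^2)$. The terms in $\nu$ then cancel, which leaves
\[
2\kappa\lambda^{-2}\big(f,(L_+\Lambda Q)_\lambda\big)=-4\kappa\lambda^{-2}(f,Q_\lambda).
\]
By \eqref{mass} this is $O(\lambda^{1/2}D)$. By \eqref{self} and \eqref{ref2},
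\[
\|V_\tau+\kappa XN_\tau\|+\|X\cdot V_\tau\|\lesssim\lambda^{3/4},\qquad\|\mathcal AU_\tau\|\lesssim1,
\]
so the second bracket is $O(\lambda^{3/4}D)$. The third bracket is $O(D^2)$. Hence $|III|\lesssim\lambda^{1/2}D^2$.

\medskip\noindent\textbf{Term $IV$.}
The contributions of $e$ and $n^*U$ are $O(\delta D)$. Since $n^*$ is real and bounded in $W^{1,\infty}$, both
\[
(\cG,in^*f)=(\nabla f,if\nabla n^*)+(\nu n^*U,if)\qquad\text{and}\qquad(\mathcal Af,n^*f)
\]
are $O(\lambda D^2)$.

\medskip
Altogether, $\dot F\ge-\frac\kappa4\|w\|^2-C\lambda^{1/2}D^2-C\delta D$. By \eqref{Fcoer}, this implies \eqref{Fdot} when $\tau$ is large.
\end{proof}

\section{Existence and uniqueness}
\begin{proof}[Proof of Theorem \ref{exist}]
Take $Z$ from Theorem \ref{app}, with $A$ large. In this proof, exponents denoted by $C$ are independent of $A$, and all constants are independent of the index $k$ below. Let $\dot\vartheta=\Omega$ and
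\[
\hat Z=(\hat U,\hat N,\hat V)=(e^{i\vartheta}U,\,N+n^*,\,V+v^*).
\]
This curve satisfies the two acoustic equations in \eqref{Z} exactly, and the Schr\"odinger equation with error $\hat e=e^{i\vartheta}(e-n^*U)$. For large $t$, $n^*$ vanishes on $|x|\le1$, while $U=P_\lambda$ is rapidly decreasing at scale $\lambda$. So by \eqref{poly},
\begin{equation}\label{hat}
\|\partial_t^j\nabla^l\hat e\|\lesssim\lambda^{A+1-l-2j},\qquad\|\partial_t^j\nabla^l\hat Z\|\lesssim\lambda^{-1-l-2j}.
\end{equation}
For large integers $k$, let $z_k$ be the solution with $z_k(k)=\hat Z(k)$. It is smooth and radial, has the mass of $Q$, and is global by Theorem \ref{upper}. Put $\xi=(\xi_u,\xi_n,\xi_v)=z_k-\hat Z$.

\medskip\noindent\textbf{Step 1: a bound in $\cH$.}
At $t=k$, \eqref{orth} holds with $\tau=k$, $\theta=\vartheta(k)$ and $\zeta=0$. By Lemma \ref{ift}, the parameters can be continued backward as long as $D\le\lambda^{1/2}$, $|\tau-t|\le1$ and $t\ge T$, where $T$ is large. On such an interval $\delta\lesssim\lambda^A$, and \eqref{Fdot} gives
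\[
D(t)\lesssim\int_t^ke^{\kappa(s-t)/2}e^{-A\kappa s}\,ds\lesssim\lambda^A .
\]
Integrating the bounds on $p$ and $q$ gives first $|\tau-t|\lesssim\lambda^A$, and then $|\theta-\vartheta(t)|\lesssim\lambda^{A-2}$. By continuity these bounds hold on all of $[T,k]$. Therefore
\begin{equation}\label{step1}
\|\xi(t)\|_{\cH}\lesssim\lambda^{A-3},\qquad T\le t\le k .
\end{equation}

\medskip\noindent\textbf{Step 2: one more derivative.}
For a smooth curve $z$ define
\[
J(z)=\int|\nabla u_t|^2+n|u_t|^2+2n_t\Re(\bar uu_t)+\tfrac12n_t^2+\tfrac12|v_t|^2 .
\]
This is the Hamiltonian of the system obtained by differentiating \eqref{Z} in time. A direct computation gives
\begin{equation}\label{J}
\frac d{dt}J(z_k)=3\int n_t|u_t|^2,\qquad\frac d{dt}J(\hat Z)=3\int\hat N_t|\hat U_t|^2+O(\lambda^{A-C}),
\end{equation}
where $(u,n,v)=z_k$.

At $t=k$ we have $\xi=0$ and $\xi_t=(i\hat e,0,0)$. Consider an interval $[t,k]\subset[T,k]$ on which $\|\xi_t\|_{\cH}\le1$. By the equations and \eqref{step1}, each component of $\xi_t$ is $O(\lambda^{A-C})$ in $H^{-1}$. By interpolation,
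\[
\|\partial_t\xi_u\|_{L^2}+\|\partial_t\xi_u\|_{L^4}\lesssim\lambda^{A/4-C}.
\]

Expand $J(z_k)-J(\hat Z)$ and $\int n_t|u_t|^2-\hat N_t|\hat U_t|^2$ in terms of $\xi$. Apart from the three squares displayed below, each term is of one of three kinds:
\begin{itemize}
\item it contains a factor $\xi_u$ or $\xi_n$ with no time derivative;
\item it contains a factor $\partial_t\xi_u$ with no spatial derivative;
\item it is linear in $\xi_t$, with a coefficient built from $\hat Z$.
\end{itemize}
H\"older's inequality bounds the first two kinds by $\lambda^{A/4-C}$. The $H^{-1}$ bound and \eqref{hat} do the same for the third. Hence
\[
J(z_k)-J(\hat Z)=\|\nabla\partial_t\xi_u\|^2+\tfrac12\|\partial_t\xi_n\|^2+\tfrac12\|\partial_t\xi_v\|^2+O(\lambda^{A/4-C}),
\]
and by \eqref{J} the time derivative of the left side is $O(\lambda^{A/4-C})$. Integrating from $k$ gives $\|\xi_t\|_{\cH}\lesssim\lambda^{A/8-C}$. For $A$ and $T$ large, this improves the assumed bound, so it holds on $[T,k]$.

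The equations also give
\begin{gather*}
\Delta\xi_u=-i\partial_t\xi_u+\hat N\xi_u+\xi_n(\hat U+\xi_u)-\hat e,\\
\nabla\xi_n=-\partial_t\xi_v-\nabla(|u|^2-|\hat U|^2),\qquad\nabla\cdot\xi_v=-\partial_t\xi_n .
\end{gather*}
In the first equation, $\|\xi_n\xi_u\|\lesssim\|\xi_n\|\|\xi_u\|_{H^2}$ can be absorbed. So, fixing $A$ large enough,
\begin{equation}\label{step2}
\|\xi\|_{\cH}+\|\nabla\xi\|_{\cH}+\|\xi_t\|_{\cH}\lesssim\lambda^{10}\qquad\text{on }[T,k].
\end{equation}

\medskip\noindent\textbf{Step 3: the limit.}
By \eqref{step2} and the Arzel\`a--Ascoli theorem, a subsequence of $z_k$ converges weakly in $\cH$ at each time, and strongly on compact sets in space and time. The limit $z$ is radial, is locally Lipschitz into $\cH$, solves \eqref{Z}, and satisfies \eqref{step2} at almost every $t\ge T$. By uniqueness it is a solution in the sense of Theorem \ref{lwp}.

Its mass is conserved and tends to $\|Q\|^2$, so $\|u\|=\|Q\|$. By Theorem \ref{upper} it extends to all of $\R$. Estimate \eqref{asym} follows from \eqref{step2} and \eqref{ref2}. Finally, \eqref{Hval} follows by letting $t\to\infty$ in \eqref{exact} and in $\|v\|^2$, since $(n^*,v^*)$ vanishes near the origin and $\|n^*\|^2+\|v^*\|^2$ is constant.
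\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}]
By \eqref{step2} with $h=0$, the curve $Z=R_\vartheta z_\kappa$ is a reference curve with $e=0$. Compare $z$ with it, taking $n^*=0$ and $v^*=0$. By \eqref{close}, \eqref{ref2} and Lemma \ref{ift}, for all large $t$ there are parameters satisfying \eqref{orth}, with $\tau-t\to0$ and $D\lesssim\lambda^{3/4}$.

Since $\delta=0$, Theorem \ref{diff} shows that $e^{\kappa t}F$ is nondecreasing. It is also nonnegative and $O(\lambda^{1/2})$, so it vanishes identically. Therefore $\zeta=0$ and $p=0$, which forces $\tau=t$. Thus at some time $z$ and $z_\kappa$ differ only by a phase in $u$, and by Theorem \ref{lwp} they do so at all times.
\end{proof}

\begin{thebibliography}{GLM26}

\bibitem[BC96]{BC}
J. Bourgain and J. Colliander. On wellposedness of the Zakharov system. \emph{Internat. Math. Res. Notices}, 1996(11):515--546, 1996.

\bibitem[Che26]{Chen}
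X. Chen. Logarithmic concentration for the focusing cubic Schr\"odinger equation on the two-dimensional torus. arXiv:2610.00241, 2026.

\bibitem[Dod21a]{D1}
B. Dodson. A determination of the blowup solutions to the focusing, quintic NLS with mass equal to the mass of the soliton. arXiv preprint, April 2021.

\bibitem[Dod21b]{D2}
B. Dodson. A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton. arXiv:2106.02723, 2021.

\bibitem[DM09]{DM}
T. Duyckaerts and F. Merle. Dynamic of threshold solutions for energy-critical NLS. \emph{Geom. Funct. Anal.}, 18:1787--1840, 2009.

\bibitem[GLM26]{GLM}
T.-E. Ghoul, J. Liu, and N. Masmoudi. Asymptotic stability of self-similar blow-up for the two-dimensional Zakharov system. arXiv:2611.16731, 2026.

\bibitem[GTV97]{GTV}
J. Ginibre, Y. Tsutsumi, and G. Velo. On the Cauchy problem for the Zakharov system. \emph{J. Funct. Anal.}, 151:384--436, 1997.

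\bibitem[GM94a]{GM1}
L. Glangetas and F. Merle. Existence of self-similar blow-up solutions for Zakharov equation in dimension two. I. \emph{Comm. Math. Phys.}, 160:173--215, 1994.

\bibitem[GM94b]{GM2}
L. Glangetas and F. Merle. Concentration properties of blow-up solutions and instability results for Zakharov equation in dimension two. II. \emph{Comm. Math. Phys.}, 160:349--389, 1994.

\bibitem[JL18]{JL}
J. Jendrej and A. Lawrie. Two-bubble dynamics for threshold solutions to the wave maps equation. \emph{Invent. Math.}, 213:1249--1325, 2018.

\bibitem[Kwo89]{Kw}
M. K. Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. \emph{Arch. Rational Mech. Anal.}, 105:243--266, 1989.

\bibitem[Liu26]{Liu}
J. Liu. Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions. arXiv:2611.38976, 2026.

\bibitem[MR18]{MR}
Y. Martel and P. Rapha\"el. Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 51:701--737, 2018.

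\bibitem[MN09]{MN}
N. Masmoudi and K. Nakanishi. Uniqueness of solutions for Zakharov systems. \emph{Funkcial. Ekvac.}, 52:233--253, 2009.

\bibitem[Mer90]{M90}
F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. \emph{Comm. Math. Phys.}, 129:223--240, 1990.

\bibitem[Mer93]{M93}
F. Merle. Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power. \emph{Duke Math. J.}, 69:427--454, 1993.

\bibitem[Mer96]{M96}
F. Merle. Blow-up results of virial type for Zakharov equations. \emph{Comm. Math. Phys.}, 175:433--455, 1996.

\bibitem[OT92]{OT}
T. Ozawa and Y. Tsutsumi. Existence and smoothing effect of solutions for the Zakharov equations. \emph{Publ. Res. Inst. Math. Sci.}, 28:329--361, 1992.

\bibitem[RS11]{RS}
P. Rapha\"el and J. Szeftel. Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS. \emph{J. Amer. Math. Soc.}, 24:471--546, 2011.

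\bibitem[Wei83]{W83}
M. I. Weinstein. Nonlinear Schr\"odinger equations and sharp interpolation estimates. \emph{Comm. Math. Phys.}, 87:567--576, 1983.

\bibitem[Wei85]{W85}
M. I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.}, 16:472--491, 1985.

\bibitem[Wei86]{W86}
M. I. Weinstein. On the structure and formation of singularities in solutions to nonlinear dispersive evolution equations. \emph{Comm. Partial Differential Equations}, 11:545--565, 1986.

\bibitem[Zak72]{Zak}
V. E. Zakharov. Collapse of Langmuir waves. \emph{Sov. Phys. JETP}, 35:908--914, 1972.

\end{thebibliography}
\end{document}
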